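\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cornn}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{rems}[rem]{Remarks}
\newtheorem{exa}[rem]{Example}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\mf}{\mathfrak}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\rad}{{\rm rad}\,}
\newcommand{\oo}{{\rm o}}

\begin{document}

\title[Spin decomposition numbers]{Translation functors and decomposition numbers for spin representations of the symmetric group}
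\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and let $\lambda$ be a strict partition with $r$ parts. Suppose that $p>2r$ and that $p$ divides none of the sums $\lambda_i+\lambda_j$, $i\le j$. We show that the spin representation labelled by $\lambda$ has the same decomposition numbers modulo $p$ as the Specht module labelled by $\lambda-(r,\ldots,2,1)$, whatever the degree and the defect. It follows that these numbers are values of $p$-Kazhdan--Lusztig polynomials. We also give a cap diagram formula for the decomposition numbers of all spin representations with $\lambda_1<p$. The proofs adapt the combinatorial translation principle of Li and Tange to the Sergeev superalgebra.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about the decomposition numbers of the double covers of the symmetric groups in odd characteristic $p$.

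For the symmetric group itself much is known about partitions with a bounded number of rows. James \cite{J} found the decomposition numbers for two rows. For $r$ rows, Donkin \cite{Do} and Erdmann \cite{Er} identified them with filtration multiplicities in tilting modules for $\GL_r$, and Riche and Williamson \cite{RW} expressed these through $p$-Kazhdan--Lusztig polynomials. It is natural to ask for a result of this kind for the spin representations, which are labelled in characteristic $0$ by strict partitions. To our knowledge none has been available, even for two rows.

Brundan and Kleshchev \cite{BK1,BK2} classified the modular irreducible spin representations and found the leading constituent of each reduction modulo $p$. Complete decompositions are known for the basic and second basic representations \cite{Wa}, in blocks of weight one \cite{Mu}, and in RoCK blocks of abelian defect \cite{FKM}. For two rows, Morotti \cite{Mo} identified the possible composition factors and computed some of the multiplicities. Leclerc and Thibon \cite{LT} proposed the canonical basis of a Fock space of type $A^{(2)}_{p-1}$ as an approximation to the decomposition matrix. Fayers computed this basis in weight two \cite{F1}, and related it in certain weight spaces to the canonical basis of an untwisted Fock space \cite{F2}. The latter is the closest precedent for our first result, but it concerns canonical bases and not decomposition numbers.

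Call a strict partition $\lambda$ \emph{typical} if $p$ divides none of the sums $\lambda_i+\lambda_j$, $i\le j$. This means that $\lambda$ has as few parts as its $p$-bar core. For fixed $r$ and large $p$, most strict partitions with $r$ parts are typical. We answer the above question for all typical $\lambda$ with $r<p/2$ parts: the spin representation labelled by $\lambda$ decomposes exactly like the Specht module $S^{\lambda-\rho}$, where $\rho=(r,\ldots,2,1)$. No assumption is made on the weight of the block. Conversely, the decomposition numbers of every Specht module with fewer than $p/2$ rows occur in this way, so the spin problem contains the ordinary one in this range. We also treat all strict partitions with $\lambda_1<p$, typical or not, and there the answer is a closed formula in terms of cap diagrams. We do not solve the spin decomposition problem in general. In particular, we leave open the two-part partitions $(a,b)$ with $a\ge p$ and $p\mid ab(a+b)$.

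The strategy comes from the work of Li and Tange \cite{LiT} on the symplectic group, which builds on \cite{CdV} and \cite{BS}. One truncates to a suitable set of labels, records the labels on a line obtained by folding $\mb Z/p\mb Z$, and moves arrows along this line with translation functors until a known case is reached. In \cite{LiT} the known case is supplied by the Jantzen sum formula. We obtain it instead by tensoring with the basic spin module, and here too it is essential that certain hook lengths are less than $p$. This step is a finite group analogue of the functors used by Frisk and Mazorchuk \cite{FM} for the queer Lie superalgebra in characteristic $0$. The word ``typical'' is also borrowed from that theory, see \cite{Pe}.

The sections are arranged as follows. Section~\ref{s.prelim} fixes notation and collects the results that we quote. In Section~\ref{s.basic} we settle one family of blocks, see Proposition~\ref{prop.base}. In Section~\ref{s.translation} we compare the translation functors of the two theories and prove a translation principle, Proposition~\ref{prop.translation}. In Section~\ref{s.arrows} we use arrow diagrams to show that every typical partition can be reached from the family of Section~\ref{s.basic}. Our first main result, Theorem~\ref{thm.typical}, and its corollaries are in Section~\ref{s.typical}. Our second main result, Theorem~\ref{thm.caps}, is proved in Section~\ref{s.caps}.

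\section{Preliminaries}\label{s.prelim}
Throughout, $p=2h+1$ is an odd prime and congruences are modulo $p$. We let $\mc O$ be a complete discrete valuation ring with maximal ideal $\mf m$, fraction field $K$ of characteristic $0$ and algebraically closed residue field $k$ of characteristic $p$. Each argument involves only finitely many degrees, and we take $K$ large enough to split all algebras in these degrees. The length of a partition $\alpha$ is $l(\alpha)$, its transpose is $\alpha^T$, and $\unrhd$ is the dominance order.

For the symmetric group $\Sym_n$ we refer to \cite{J} and \cite[Part~I]{Kl}. The Specht module over a ring $R$ is $S^\alpha_R$, and $S^\alpha=S^\alpha_k$. If $\alpha$ is $p$-regular, then $S^\alpha$ has a simple, self-dual head $D^\alpha$, and the composition factors of $\rad S^\alpha$ are of the form $D^\beta$ with $\beta\rhd\alpha$. Two Specht modules lie in the same block if and only if the contents of their nodes form the same multiset modulo $p$. The $i$-restriction functor $e_i$ is exact, and $e_i[S^\alpha]$ is the sum of the $[S^\beta]$ with $\beta$ obtained from $\alpha$ by removing a node of content $\equiv i$. We put $e_i^{(m)}=e_i^m/m!$.

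We call a $k\Sym_n$-module an \emph{$r$-row module} if all its composition factors $D^\alpha$ have $l(\alpha)\le r$. For $r<p$, the $[S^\alpha]$ with $l(\alpha)\le r$ form a basis of the Grothendieck group of $r$-row modules. The restriction of an $r$-row module to $\Sym_j$, $j\le n$, is again an $r$-row module.

For spin representations we refer to \cite[Part~II]{Kl}. They are the supermodules for the twisted group superalgebra $\mc T_n$ of $\Sym_n$. It is more convenient to use the \emph{Sergeev superalgebra} $\mc Y_n=\mc C_n\rtimes\Sym_n$. Here $\Sym_n$ is even and permutes the odd generators $c_1,\ldots,c_n$ of the Clifford algebra $\mc C_n$, which anticommute and square to $1$. By a $\mc Y_n$-module we mean a finitely generated supermodule. Homomorphism spaces include odd maps, and in Grothendieck groups a module is identified with its parity shift. An irreducible module $L$ has $\dim\End(L)=1$ or $2$; this number is its \emph{type}. We extend the scalars of the Grothendieck groups to $\mb R$ and define the \emph{normalised class}
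$$\la L\ra=[L]/\sqrt{\dim\End(L)}\,.$$
A semisimple module with class $\sum_Lt_L\la L\ra$ has an endomorphism algebra of dimension $\sum_Lt_L^2$.

The irreducible $K\mc Y_n$-modules $S(\lambda)$ are labelled by the strict partitions $\lambda$ of $n$, and the type of $S(\lambda)$ depends only on the parity of $l(\lambda)$. We write $\sigma_\lambda$ for the reduction modulo $\mf m$ of $\la S(\lambda)\ra$, and $[S(\lambda):D]$ for the composition multiplicity of $D$ in a reduction of $S(\lambda)$. If $\la D\ra$ has a nonzero \emph{integral} coefficient in $\sigma_\lambda$, then $D$ and $S(\lambda)$ have the same type, because $\sqrt2$ is irrational, and the coefficient equals $[S(\lambda):D]$. Since $\mc Y_n\cong\mc T_n\ot\mc C_n$, the coefficients of the $\sigma_\lambda$ are the same for $\mc T_n$ as for $\mc Y_n$. So our results hold verbatim for $\mc T_n$.

A node in column $a$ of the unshifted diagram of $\lambda$ has \emph{residue} $i\in\{0,\ldots,h\}$ if $a\equiv i+1$ or $a\equiv-i$. The algebra $\mc O\mc Y_n$ is a direct product of \emph{blocks} indexed by multisets of residues, and $S(\lambda)$ belongs to the block given by the residues of its nodes. For $1\le j\le h$ put
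$$d_j(\lambda)=\#\{t\,|\,\lambda_t\equiv j\}-\#\{t\,|\,\lambda_t\equiv-j\}\,.$$
Counting residues row by row shows that two strict partitions of $n$ lie in the same block if and only if they have the same $d_j$ for all $j$. We have $\sum_j|d_j(\lambda)|\le l(\lambda)$, with equality precisely when $\lambda$ is typical. Hence:
\begin{equation}\label{eq.sameblock}
\parbox{.85\textwidth}{\emph{if $\lambda$ is typical, then a strict partition with at most $l(\lambda)$ parts in the block of $\lambda$ has the same multiset of parts modulo $p$ as $\lambda$.}}
\end{equation}

Restriction from $k\mc Y_n$ to $k\mc Y_{n-1}$ is the direct sum of exact functors $E_0,\ldots,E_h$, and the branching rule in characteristic $0$ gives
\begin{equation}\label{eq.branch}
E_i\sigma_\lambda=2\sum_\mu\sigma_\mu+\sqrt2\,\sigma_{\lambda^-}\,.
\end{equation}
The sum is over the strict partitions $\mu$ with $l(\mu)=l(\lambda)$ obtained by removing a node of residue $i$ from $\lambda$. The last term is present only if $i=0$ and $\lambda$ has a part $1$, and then $\lambda^-$ is $\lambda$ without this part. We put
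$$E_0^{(m)}=\frac{E_0^m}{2^{m/2}\,m!}\quad\text{and}\quad E_i^{(m)}=\frac{E_i^m}{2^m\,m!}\quad(i\ne0)\,.$$
The following is a basic fact of modular branching theory. It is contained in \cite[Ch.~5]{Kl} for $\Sym_n$ and in \cite[Ch.~16, 17]{Kl} for $\mc Y_n$; the denominators above are the normalised dimensions of the Kato modules $L(i^m)$.

\begin{lem}\label{lem.top}\
\begin{enumerate}[{\rm(i)}]
\item Let $D$ be an irreducible $k\Sym_n$-module with $e_i^{m+1}D=0$. Then $e_i^{(m)}[D]$ is $0$ or the class of an irreducible module.
\item Let $D$ be an irreducible $k\mc Y_n$-module with $E_i^{m+1}D=0$. Then $E_i^{(m)}\la D\ra$ is $0$ or equals $\la D'\ra$ for an irreducible module $D'$. In the second case $D$ is determined by $i$, $m$ and $D'$.
\end{enumerate}
\end{lem}

We will also use that the irreducible $k\mc Y_n$-modules are self-dual for the anti-automorphism which fixes the $c_i$ and inverts permutations, see \cite[Ch.~17]{Kl}.

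For a $\Sym_n$-module $N$ we put $\Ind\,N=\mc Y_n\ot_{\Sym_n}N=\mc C_n\ot N$. This is the tensor product of $N$ with the basic spin module $\mc C_n$. The functor $\Ind$ is exact, and it is both left and right adjoint to restriction. The adjunctions are given by $\eta:N\to\Ind\,N$, $v\mapsto1\ot v$, and by the map $\pi:\Ind\,N\to N$ which takes the coefficient of $1\in\mc C_n$. By a theorem of Stembridge \cite[Thm.~9.3]{St},
\begin{equation}\label{eq.stembridge}
[\Ind\,S^\nu_K]=\sum_\lambda2^{l(\lambda)/2}g_{\lambda\nu}\la S(\lambda)\ra\,,
\end{equation}
where $P_\lambda=\sum_\nu g_{\lambda\nu}s_\nu$ is the expansion of Schur's $P$-function in Schur functions. If $g_{\lambda\nu}\ne0$, then $\lambda\unrhd\nu$, so $l(\lambda)\le l(\nu)$.

The next lemma is where hook lengths enter.

\begin{lem}\label{lem.hook}
Assume $p>2r$. If $D^\gamma$ and $D^\gamma\ot\sgn$ are both $r$-row modules, then $\gamma\subseteq(r^r)$. Every $\gamma\subseteq(r^r)$ is a $p$-core, so that $S^\gamma$ is irreducible and projective.
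\end{lem}
\begin{proof}
The hook lengths of a partition $\gamma\subseteq(r^r)$ are at most $2r-1$, which gives the second assertion. We prove the first by induction on $|\gamma|$. If $\gamma\ne\emptyset$, then by the modular branching rule the restriction of $D^\gamma$ has a composition factor $D^\beta$, where $\beta$ is $\gamma$ with one node removed. This factor satisfies the hypothesis, so $\beta\subseteq(r^r)$. Therefore $\gamma_1\le r+1$ and $l(\gamma)\le r$, and all hook lengths of $\gamma$ are at most $2r<p$. So $\gamma$ is a $p$-core and $D^\gamma\ot\sgn=D^{\gamma^T}$. This forces $\gamma_1\le r$.
\end{proof}

\section{Tensoring with the basic spin module}\label{s.basic}
In Sections~\ref{s.basic}--\ref{s.typical} we assume $p>2r$ and put $\rho=(r,r-1,\ldots,1)$. In this section we fix $w\ge0$ and put $n=r^2+pw$. Let $U$ be the set of $u\in\mb Z_{\ge0}^r$ with coordinate sum $w$. For $u\in U$ we define partitions $\lambda(u)$ and $\nu(u)$ of $n$ as follows:
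\begin{align*}
\lambda(u)\ &\text{ has the parts }\ 2i-1+pu_i\,,\quad1\le i\le r\,,\\
\nu(u)+\rho\ &\text{ has the parts }\ r+i+pu_i\,,\quad1\le i\le r\,.
\end{align*}
The $\lambda(u)$ are typical, since a sum of two of the numbers $1,3,\ldots,2r-1$ is even and less than $2p$. They lie in one block $B$ of $\mc O\mc Y_n$, and by \eqref{eq.sameblock} they are all the labels in $B$ with at most $r$ parts. The $\nu(u)$ are all the labels with at most $r$ parts in the block $b$ of $\mc O\Sym_n$ with $p$-core $(r^r)$.

\begin{lem}\label{lem.g}
For $u,v\in U$ we have $g_{\lambda(u),\nu(v)}=\delta_{uv}$.
\end{lem}
\begin{proof}
We work in $r$ variables and write $a_y$ for the alternant with exponent vector $y$. For $\lambda$ strict of length $r$, the definition of $P_\lambda$ (see \cite[III.2, III.8]{Mac}) gives $a_\rho P_\lambda=s_\rho a_\lambda$, since $s_\rho=x_1\cdots x_r\prod_{i<j}(x_i+x_j)$. Write $s_\rho=\sum_\zeta m_\zeta x^\zeta$ and $y=(2i-1+pu_i)_i$. Then
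$$\sum_\nu g_{\lambda(u),\nu}\,a_{\nu+\rho}=\epsilon\sum_\zeta m_\zeta\,a_{y+\zeta}\,,$$
where $\epsilon$ is the sign of the permutation that sorts $y$. If $m_\zeta\ne0$, then $1\le\zeta_i\le r$ for all $i$ and $\sum\zeta_i^2\le\sum\rho_i^2$.

Suppose that $m_\zeta\ne0$ and $a_{y+\zeta}=\pm a_{\nu(v)+\rho}$. Then the numbers $z_i=2i-1+\zeta_i$ are, modulo $p$, a permutation of $r+1,\ldots,2r$. As $2\le z_i\le3r-1$ and $p>2r$, they are a permutation of these numbers in $\mb Z$. By the rearrangement inequality, $\sum\zeta_i^2=\sum(z_i-2i+1)^2$ is minimal only when $z_i=r+i$ for all $i$, and the minimum is $\sum\rho_i^2$. So $\zeta=\rho$ and $m_\zeta=1$. Finally, $y+\rho=(r+i+pu_i)_i$ is sorted by the same permutation as $y$, which gives $\epsilon\,a_{y+\rho}=a_{\nu(u)+\rho}$.
\end{proof}

Let $\Phi$ be the functor $\Ind$ followed by projection onto $B$. By \eqref{eq.stembridge} and Lemma~\ref{lem.g},
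\begin{equation}\label{eq.Phi}
[\Phi S^{\nu(u)}_K]=2^{r/2}\la S(\lambda(u))\ra\,.
\end{equation}
Let $\mc A$ be the category of $r$-row $k\Sym_n$-modules in $b$.

\begin{lem}\label{lem.Z}
For $N\in\mc A$ let $Z(N)$ be the largest $\Sym_n$-submodule of $\Phi N$ which lies in $\mc A$.
\begin{enumerate}[{\rm(i)}]
\item $Z(N)$ is a direct summand of the $\Sym_n$-module $\Phi N$, and a complement has no nonzero submodule or quotient in $\mc A$.
\item The functor $Z$ is exact, and $[Z(N)]=2^r[N]$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $H_j=\Sym_{n-j}\times\Sym_j$, and let $\sgn_j$ be the sign character of its second factor. The products of $j$ distinct generators span a $\Sym_n$-submodule of $\mc C_n$, which is induced from $\sgn_j$. So as $\Sym_n$-modules
$$\Ind\,N\cong\bigoplus_{j=0}^n(N\ot\sgn_j){\uparrow}_{H_j}^{\Sym_n}\,.$$
As an $H_j$-module, write $N=N_j\oplus N_j'$, where $N_j$ is the component in the blocks of $\Sym_j$ labelled by the $p$-cores $\gamma\subseteq(r^r)$ of size $j$. Let $X(N)$ be the $b$-component of $\bigoplus_j(N_j\ot\sgn_j){\uparrow}$. Let $X'(N)$ be the sum of its other block components and the modules $(N_j'\ot\sgn_j){\uparrow}$. Then $X$ and $X'$ are exact functors and $\Ind\,N=X(N)\oplus X'(N)$.

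By Lemma~\ref{lem.hook}, no $\Sym_j$-composition factor of $N_j'\ot\sgn_j$ is an $r$-row module. So Frobenius reciprocity, in both directions, shows that $X'(N)$ has no nonzero submodule or quotient in $\mc A$.

Next we show that $X(N)\in\mc A$. By exactness we may assume $N=S^\nu$ with $\nu=\nu(u)$, and it is enough to consider the constituents in characteristic $0$. Let $S_K^{\nu'}$ be one of these. It lies in $b$ and occurs in $(S_K^\alpha\boxtimes S_K^{\gamma^T}){\uparrow}$, for some $\alpha$ and some $\gamma\subseteq(r^r)$ with nonzero Littlewood--Richardson coefficient $c^\nu_{\alpha\gamma}$. Then $\nu_i-\alpha_i\le\gamma_1\le r$ for all $i$. The content of the last node in a row of $\nu$ is congruent to one of $0,\ldots,r-1$. So the contents of the nodes of $\nu/\alpha$ are congruent to integers between $1-r$ and $r-1$, and none of them is congruent to $-r$. The same holds for $\nu'/\alpha$, because $\nu$ and $\nu'$ lie in the same block. Hence $\nu'$ does not contain the node $(r+1,1)$, and $l(\nu')\le r$.

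It follows that there are no nonzero homomorphisms between $X(N)$ and $X'(N)$ in either direction. So the idempotent of $B$ preserves both summands, and $Z(N)=X(N)\cap\Phi N$. This proves (i). It also shows that $Z$ is a direct summand of the functor $X$, and is therefore exact.

The definitions of $X$ and $X'$ make sense for the lattice $S=S^{\nu(u)}_{\mc O}$ and commute with reduction. There are no nonzero homomorphisms between $X(S)$ and $X'(S)$, as there are none after reduction. So $X(S)\cap\Phi S$ is a direct summand of $\Phi S$ which reduces to $Z(S^{\nu(u)})$. All constituents of $K\ot X(S)$ are of the form $S_K^{\nu(v)}$. No such constituent occurs in $K\ot X'(S)$, since the corresponding pure sublattice would reduce to a submodule in $\mc A$. By adjunction and \eqref{eq.Phi}, the multiplicity of $S_K^{\nu(v)}$ in $K\ot\Phi S$ is
$$\dim\Hom_{K\mc Y_n}(\Phi S_K^{\nu(v)},\Phi S_K^{\nu(u)})=2^r\delta_{uv}\,.$$
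So $[Z(S^{\nu(u)})]=2^r[S^{\nu(u)}]$. These classes span the Grothendieck group of $\mc A$, and (ii) follows.
\end{proof}

\begin{prop}\label{prop.base}
For every $u\in U$ there is an irreducible $k\mc Y_n$-module $D_u$ with $[\Phi D^{\nu(u)}]=2^{r/2}\la D_u\ra$. Consequently
$$\sigma_{\lambda(u)}=\sum_{v\in U}[S^{\nu(u)}:D^{\nu(v)}]\,\la D_v\ra\,.$$
\end{prop}
\begin{proof}
The formula follows from the first assertion, \eqref{eq.Phi} and the exactness of $\Phi$. Put $\nu=\nu(u)$, $N=D^\nu$ and $M=\Phi N$. Let $L=\Phi S^\nu_{\mc O}$, let $A=\End_{\mc O\mc Y_n}(L)$ and let $\bar A=A/\mf mA$. By \eqref{eq.Phi}, $K\ot A$ is a simple superalgebra of dimension $2^r$. We will show that $\End(M)=\bar A$, that this algebra is semisimple, and then that $M$ is semisimple and isotypic.

For $N_1,N_2\in\mc A$, adjunction gives
\begin{equation}\label{eq.hom}
\Hom_{k\mc Y_n}(\Phi N_1,\Phi N_2)\cong\Hom_{k\Sym_n}(N_1,Z(N_2))\,.
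\end{equation}
By Lemma~\ref{lem.Z}(ii) we get $\dim\End(M)\le2^r$, and $\Hom(\Phi N',M)=0$ for every irreducible $N'\not\cong N$ in $\mc A$. So $\Hom(\Phi(\rad S^\nu),M)=0$. Therefore every endomorphism of $\Phi S^\nu$ preserves $\Phi(\rad S^\nu)$ and induces an endomorphism of $M$. If the induced map is $0$, then the original one corresponds under \eqref{eq.hom} to a map $S^\nu\to Z(\rad S^\nu)$. Such a map is $0$, because the head $N$ of $S^\nu$ is not a composition factor of the target. So we have inclusions
$$\bar A\subseteq\End(\Phi S^\nu)\subseteq\End(M)\,,$$
and by dimensions they are equalities. Now \eqref{eq.hom} and Lemma~\ref{lem.Z}(ii) show that $Z(N)$ is a direct sum of $2^r$ copies of $N$.

We regard endomorphisms of $L$ and $M$ as endomorphisms of the full induced modules, by extending them by zero on the other blocks. For $\varphi\in A$ the map $\pi\varphi\eta$ is an endomorphism of $S^\nu_{\mc O}$, so it is a scalar $t(\varphi)\in\mc O$. Its reduction $\bar t$ is given by the same formula for $N$ and $M$. By the two adjunctions, $\varphi\mapsto\varphi\eta$ and $\psi\mapsto\pi\psi$ are bijections from $\bar A=\End(M)$ onto $\Hom_{k\Sym_n}(N,M)$ and $\Hom_{k\Sym_n}(M,N)$. By Lemma~\ref{lem.Z}(i), $M$ is the direct sum of copies of $N$ and a $\Sym_n$-module with no nonzero maps to or from $N$. So composition is a perfect pairing between these two spaces. In other words, the form $(\varphi,\psi)\mapsto\bar t(\psi\varphi)$ on $\bar A$ is nondegenerate.

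We now compute $t$. The module $\Ind\,S^\nu_{\mc O}$ is the direct sum of the $2^n$ subspaces $c\ot S^\nu_{\mc O}$, where $c$ is a product of distinct generators in increasing order. If $\varphi$ is even, then each of its diagonal blocks for this decomposition is the scalar $t(\varphi)$. If $\varphi$ is odd, then these blocks and $t(\varphi)$ are $0$. So $t$ is a multiple of the trace on $L$. As $K\ot A$ is a simple superalgebra, this trace is a multiple of the trace $\Tr_A$ of the regular representation. Evaluating at $1$ we obtain
$$t=t(1)\,2^{-r}\,\Tr_A\,,\qquad t(1)\,2^{-r}\in\mc O\,.$$
Hence the trace form of the regular representation of $\bar A$ is nondegenerate. The Jacobson radical lies in the radical of this form, so $\bar A$ is semisimple.

Let $D$ be an irreducible submodule of $M$. Since $\Ind$ is right adjoint to restriction, $\Hom_{k\Sym_n}(D,N)\ne0$. Both $D$ and $N$ are self-dual, so also $\Hom_{k\Sym_n}(N,D)\ne0$, and $D$ is a quotient of $M$. So there is a homogeneous $\varphi\in\bar A$ with image $D$. As $\bar A$ is semisimple, there is a $\psi\in\bar A$ with $\varphi\psi\varphi=\varphi$, and we may take $\psi$ homogeneous. Then $\varphi\psi$ is an even idempotent with image $D$. Thus every irreducible submodule of $M$ is a direct summand, and $M$ is semisimple.

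The projection onto an isotypic component of $M$ is an even central idempotent of $\bar A$. Lift it to an even idempotent $e\in A$. The direct summands $eA(1-e)$ and $(1-e)Ae$ of $A$ reduce to $0$, so they are $0$ and $e$ is central. Since $K\ot A$ is a simple superalgebra, $e=1$. So $[M]=c\,\la D_u\ra$ for one irreducible module $D_u$, and $c^2=\dim\End(M)=2^r$.
\end{proof}

\begin{rem}
Under Schur--Sergeev duality the functor $\Ind$ corresponds to restriction from the queer supergroup $Q(r)$ to $\GL_r$. The partitions $\gamma\subseteq(r^r)$ in the proof of Lemma~\ref{lem.Z} are those in the Cauchy decomposition of the exterior algebra of the odd part of its Lie superalgebra. We do not use this interpretation.
\end{rem}

\section{Translation functors}\label{s.translation}
Let $\mc P_r$ be the set of strict partitions with exactly $r$ parts. The map $\lambda\mapsto\lambda-\rho$ is a bijection from $\mc P_r$ onto the set of partitions with at most $r$ parts. By a \emph{class} we mean the set of all $\lambda\in\mc P_r$ with a given size and a given multiset of parts modulo $p$. For a class $C$, the $\lambda-\rho$ with $\lambda\in C$ are the labels with at most $r$ parts in one block of a symmetric group. So the $[S^{\lambda-\rho}]$ and the $[D^{\lambda-\rho}]$, $\lambda\in C$, are two bases of the same real vector space $G(C)$. We call the elements of the second basis \emph{irreducible}.

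Suppose that the members of $C$ have exactly $m$ parts $\equiv a$. The last node in row $i$ of $\lambda-\rho$ has content $\lambda_i-r-1$. So $e_{a-r-1}^{m+1}$ is zero on $G(C)$, and the operator $L_a=e_{a-r-1}^{(m)}$ is given by
$$L_a[S^{\lambda-\rho}]=[S^{\mu-\rho}]\,,$$
where $\mu$ is obtained by subtracting $1$ from all parts $\equiv a$ of $\lambda$. The right side is to be read as $0$ if $\mu\notin\mc P_r$. By Lemma~\ref{lem.top}(i), $L_a$ sends each irreducible element to an irreducible element or to $0$. If $a\not\equiv1$ and there are no parts $\equiv a-1$, then $\lambda\mapsto\mu$ is a bijection between two classes, and $L_a$ is a bijection on the irreducible elements. In this case we call $L_a$ an \emph{equivalence}.

For a class $C$ of typical partitions, let $\iota_C$ be the linear map on $G(C)$ with
$$\iota_C[S^{\lambda-\rho}]=\sigma_\lambda\,.$$
We call $C$ \emph{good} if $\iota_C$ sends every irreducible element to the normalised class of an irreducible module. Our aim is to show that all typical classes are good.

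\begin{lem}\label{lem.start}
The classes whose parts are congruent to $1,3,\ldots,2r-1$ are good.
\end{lem}
\begin{proof}
Such a class consists of the $\lambda(u)$, $u\in U$, of Section~\ref{s.basic}. Start with the class of the $\nu(u)+\rho$. For $i=1,\ldots,r$ in this order, lower the part $\equiv r+i$ one step at a time until it is $\equiv2i-1$. Each step is an equivalence, and their composite sends $[S^{\nu(u)}]$ to $[S^{\lambda(u)-\rho}]$. Now apply Proposition~\ref{prop.base}.
\end{proof}

We define \emph{moves} $M_0,\ldots,M_h$ on typical partitions.
\begin{itemize}
\item For $1\le j\le h$, the move $M_j$ subtracts $1$ from every part which is $\equiv j+1$ or $\equiv-j$. We let $m$ be the number of these parts.
\item The move $M_0$ subtracts $2$ from every part which is $\equiv1$. We let $m$ be twice the number of these parts.
\end{itemize}
We put $\sigma_{M_j\lambda}=0$ if $M_j\lambda\notin\mc P_r$. If $M_j\lambda\in\mc P_r$, then it is again typical. Indeed, for $j\ne0$ the only new congruence classes are $j$ and $-j-1$, and no parts $\equiv-j$ or $\equiv j+1$ remain. For $j=0$ the only new congruence class is $-1$, and no parts $\equiv1$ remain.

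\begin{lem}\label{lem.move}
Let $\lambda\in\mc P_r$ be typical, and let $j$ and $m$ be as above. Then $E_j^{(m)}\sigma_\lambda=\sigma_{M_j\lambda}$ and $E_j^{m+1}\sigma_\lambda=0$.
\end{lem}
\begin{proof}
We use \eqref{eq.branch}. Let $j\ne0$. Only the $m$ parts in question end in a node of residue $j$, each of them can be lowered only once, and they do not obstruct each other. If they can all be lowered, then this can be done in $m!$ orders, each contributing $2^m$. If one of them cannot, then both sides are $0$.

Let $j=0$ and $m=2q$. There are no parts $\equiv0$, and if $q>0$ there are no parts $\equiv-1$. If $\lambda_r>1$, then each of the $q$ parts $\equiv1$ can be lowered exactly twice. This can be done in $(2q)!/2^q$ orders, each contributing $2^{2q}$, so the total is $2^{m/2}m!$. If $\lambda_r=1$, then at most $m-1$ nodes of residue $0$ can be removed, and both sides are $0$.
\end{proof}

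\begin{lem}\label{lem.independent}
For every typical class $C$ the map $\iota_C$ is injective.
\end{lem}
\begin{proof}
We argue by induction on the size, for all $r$ with $p>2r$ at once. The case $r=0$ is trivial. Suppose that $\sum_{\lambda\in C}x_\lambda\sigma_\lambda=0$, and let $a\in\{1,\ldots,p-1\}$ be minimal such that there is a part $\equiv a$.

Assume $a>1$, and let $j\ne0$ be the residue of column $a$. Then $M_j$ lowers the parts $\equiv a$ and the parts $\equiv1-a$. There are no parts $\equiv a-1$, by minimality, and no parts $\equiv-a$, by typicality. So $M_j$ maps $C$ injectively into a typical class of smaller size. By Lemma~\ref{lem.move} and induction, all $x_\lambda$ are $0$.

Assume $a=1$, and let $q$ be the number of parts $\equiv1$. Applying $E_0^{(2q)}$, we get in the same way that $x_\lambda=0$ whenever $\lambda_r>1$. If $\lambda_r=1$, then $E_0^{2q-1}\sigma_\lambda$ is a nonzero multiple of $\sigma_\mu$, where $\mu$ is obtained by deleting the part $1$ and subtracting $2$ from the other parts $\equiv1$. These $\mu$ are distinct and lie in one typical class in $\mc P_{r-1}$. By induction the remaining $x_\lambda$ are $0$ as well.
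\end{proof}

A move changes the size and the multiset of parts modulo $p$ in a way which depends only on the class. So it takes a typical class $C$ to a typical class $C'$. Every $\mu\in C'$ is of the form $M_j\lambda$ with $\lambda\in C$. For $j=0$, add $2$ to the appropriate parts $\equiv-1$. For $j\ne0$, add $1$ to the appropriate numbers of parts $\equiv j$ and $\equiv-j-1$; the result is strict because $\mu$ has no parts $\equiv j+1$ or $\equiv-j$.

\begin{prop}[Translation principle]\label{prop.translation}
Suppose that a move takes the typical class $C$ to the class $C'$. If $C$ is good, then so is $C'$.
\end{prop}
\begin{proof}
Let $M_j$ be the move. Define $L:G(C)\to G(C')$ to be $L_0L_1$ if $j=0$, to be $L_{j+1}L_{-j}$ if $0<j<h$, and to be $L_{h+1}$ if $j=h$. Then $L$ sends $[S^{\lambda-\rho}]$ to $[S^{M_j\lambda-\rho}]$ if $M_j\lambda\in\mc P_r$, and to $0$ otherwise. So $L$ is surjective, and by Lemma~\ref{lem.move}
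$$E_j^{(m)}\iota_C=\iota_{C'}L\quad\text{and}\quad E_j^{m+1}\iota_C=0\,.$$
Let $y\in G(C')$ be irreducible. Since $L$ is surjective and sends irreducible elements to irreducible elements or to $0$, we have $y=Lx$ for an irreducible $x\in G(C)$. By assumption $\iota_Cx=\la D\ra$ for an irreducible module $D$. Then $E_j^{m+1}D=0$ and $E_j^{(m)}\la D\ra=\iota_{C'}y$, which is nonzero by Lemma~\ref{lem.independent}. By Lemma~\ref{lem.top}(ii) it is the normalised class of an irreducible module.
\end{proof}

\section{Arrow diagrams}\label{s.arrows}
We fold the nonzero congruence classes modulo $p$ onto a line, in the manner of \cite[Sect.~5]{LiT}. The line has $h$ \emph{vertices}, numbered $1,\ldots,h$ from left to right. Let $\lambda$ be a strict partition with no part divisible by $p$. Its \emph{arrow diagram} has an arrow $\land$ at vertex $j$ for each part $\equiv j$, and an arrow $\vee$ at vertex $j$ for each part $\equiv-j$. We write $\oo$ for a vertex without arrows. The partition $\lambda$ is typical if and only if no vertex has arrows of both kinds. In that case we call the set of arrows at a nonempty vertex a \emph{stack}. A typical class is determined by its size and its arrow diagram.

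The moves have the following effect on typical diagrams.
\begin{itemize}
\item For $0<j<h$, the move $M_j$ takes each $\land$ at vertex $j+1$ to vertex $j$, and each $\vee$ at vertex $j$ to vertex $j+1$.
\item The move $M_h$ turns a stack of $\vee$'s at vertex $h$ into a stack of $\land$'s.
\item The move $M_0$ turns a stack of $\land$'s at vertex $1$ into a stack of $\vee$'s.
\end{itemize}
So $\land$'s travel to the left and $\vee$'s to the right. Stacks of different kinds pass each other by exchanging vertices, and a stack which runs into another of the same kind merges with it. For example, when $p=7$, the partition $(5,3,1)$ has the diagram $\land\vee\land$. The move $M_2$ gives $(4,2,1)$ with diagram $\land\land\vee$, and then $M_3$ gives $(3,2,1)$ with diagram $\land\land\land$.

\begin{lem}\label{lem.reach}
Every typical arrow diagram with $r$ arrows can be obtained from the diagram of $(2r-1,\ldots,3,1)$ by a sequence of moves.
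\end{lem}
\begin{proof}
Call a diagram \emph{packed} if all its arrows are $\land$'s and its stacks occupy the vertices $1,\ldots,t$ for some $t$. Any typical diagram can be brought into packed form without merging stacks. To do this, move the rightmost stack of $\vee$'s to vertex $h$ and reverse it, and repeat until no $\vee$'s are left. Then slide the stacks to the left, starting with the leftmost one.

In the diagram of $(2r-1,\ldots,3,1)$ each stack is a single arrow. So this procedure gives single $\land$'s at the vertices $1,\ldots,r$. From there we reach every packed diagram with $r$ arrows, by merging neighbouring stacks and sliding to the left.

It remains to show that every typical diagram can be obtained from a packed one. For this we run the moves which do not merge stacks backwards. Then $\land$'s travel to the right and can be reversed at vertex $h$, while $\vee$'s travel to the left and can be reversed at vertex $1$. By the above procedure, with the roles of $\land$ and $\vee$ exchanged, we reach a diagram which consists of stacks of $\vee$'s at the vertices $1,\ldots,t$. Now reverse the stack at vertex $1$ and move it past the other stacks to vertex $t$. Then reverse the new stack at vertex $1$ and move it to vertex $t-1$, and so on. The result is packed.
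\end{proof}

\section{Decomposition numbers for typical partitions}\label{s.typical}
Recall that $\rho=(r,\ldots,2,1)$. If $\lambda\in\mc P_r$ is typical and $D^\beta$ is a composition factor of $S^{\lambda-\rho}$, then $\beta+\rho$ lies in the class of $\lambda$, so it is typical too.

\begin{thm}\label{thm.typical}
Assume $p>2r$. There are pairwise non-isomorphic irreducible $k\mc Y_n$-modules $D_\mu$, labelled by the typical partitions $\mu$ of $n$ with $r$ parts, with the following property. For every typical partition $\lambda$ of $n$ with $r$ parts, all composition factors of a reduction of $S(\lambda)$ are among the $D_\mu$, and
$$[S(\lambda):D_\mu]=[S^{\lambda-\rho}:D^{\mu-\rho}]\,.$$
\end{thm}
\begin{proof}
Let $C$ be a typical class. By Lemma~\ref{lem.reach} there is a sequence of moves from the diagram of $(2r-1,\ldots,3,1)$ to the diagram of $C$. Each of these moves lowers the size by an amount which depends only on the diagrams. Working backwards from $C$, as explained before Proposition~\ref{prop.translation}, we obtain a sequence of nonempty typical classes which ends in $C$ and in which each class is taken to the next by a move. The first class is good by Lemma~\ref{lem.start}, so $C$ is good by Proposition~\ref{prop.translation}.

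For $\mu\in C$ define $D_\mu$ by $\iota_C[D^{\mu-\rho}]=\la D_\mu\ra$. These modules are pairwise non-isomorphic by Lemma~\ref{lem.independent}, and by \eqref{eq.sameblock} different classes of size $n$ lie in different blocks. Applying $\iota_C$ to the decomposition of $[S^{\lambda-\rho}]$ gives
$$\sigma_\lambda=\sum_{\mu\in C}[S^{\lambda-\rho}:D^{\mu-\rho}]\,\la D_\mu\ra\,.$$
The coefficients are integers, so they are the composition multiplicities.
\end{proof}

The module $D_\mu$ is the unique composition factor of the reduction of $S(\mu)$ which does not occur in any $S(\lambda)$ with $\lambda\rhd\mu$ in the class of $\mu$. The matrix in the theorem is unitriangular, so it also determines the Brauer characters and the dimensions of the $D_\mu$.

Let $T(\beta)$ and $\nabla(\alpha)$ be the indecomposable tilting modules and the induced modules for $\GL_r$ over $k$. For partitions $\alpha$ and $\beta$ of the same size with at most $r<p$ parts we have $[S^\alpha:D^\beta]=(T(\beta):\nabla(\alpha))$, see \cite{Do,Er}.

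\begin{cornn}
Let $p>2r$ and let $\lambda,\mu\in\mc P_r$ be typical and of the same size. Then
$$[S(\lambda):D_\mu]=(T(\mu-\rho):\nabla(\lambda-\rho))\,.$$
In particular, these numbers are given by the values at $1$ of antispherical $p$-Kazhdan--Lusztig polynomials of affine type $A$, through the character formula of \cite{RW}.
\end{cornn}

For two rows the answer is completely explicit. Let $x=\sum_{i=0}^sx_ip^i$ be the $p$-adic expansion of a positive integer, with $x_s\ne0$. Following James, we say that $x$ \emph{contains} $y$ if $y=\sum_{i\in I}x_ip^i$ for some subset $I$ of $\{0,\ldots,s-1\}$. Combining Theorem~\ref{thm.typical} with \cite[Thm.~24.15]{J} gives the following.

\begin{cornn}
Let $p\ge5$ and let $(a,b)$ and $(c,d)$ be strict partitions of $n$ with $p\nmid abcdn$. Then
$$[S(a,b):D_{(c,d)}]=\begin{cases}1&\text{if $c-d$ contains $b-d$,}\\0&\text{otherwise,}\end{cases}$$
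and the reduction of $S(a,b)$ has no other composition factors.
\end{cornn}

\begin{exa}
Let $p=5$. The partition $(26,12)$ lies in the block with bar core $(2,1)$ and weight $7$, which has non-abelian defect groups. The composition factors of the reduction of $S(26,12)$ are $D_{(26,12)}$, $D_{(27,11)}$ and $D_{(37,1)}$, each occurring once. The last one occurs because $36=25+2\cdot5+1$ contains $11$.
\end{exa}

The irreducible Specht modules with $p$-regular labels are described by Carter's criterion, see \cite{JM}. So we also obtain the following.

\begin{cornn}
Let $p>2r$ and let $\lambda\in\mc P_r$ be typical. The reduction of $S(\lambda)$ is irreducible if and only if, in each column of the Young diagram of $\lambda-\rho$, all hook lengths have the same $p$-adic valuation.
\end{cornn}

Finally, the theorem can be read in the opposite direction.

\begin{cornn}
Let $\alpha$ be any partition with fewer than $p/2$ parts. Then there is a typical partition $\lambda$ such that the composition multiplicities of the reduction of $S(\lambda)$ are those of $S^\alpha$, under a bijection between the composition factors.
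\end{cornn}
\begin{proof}
Put $r=l(\alpha)$, so that $r\le h$. Let $a_1<\cdots<a_t$ be the integers in $\{1,\ldots,p\}$ which are congruent to a part of $\alpha+\rho$. For $i=1,\ldots,t$ in this order, lower the parts $\equiv a_i$ one step at a time until they are $\equiv i$. Each step is an equivalence in the sense of Section~\ref{s.translation}. The resulting partition $\lambda$ is typical, since $t\le h$, and $S^{\lambda-\rho}$ has the same composition multiplicities as $S^\alpha$. Now apply Theorem~\ref{thm.typical}.
\end{proof}

\begin{rems}
1.\ Typicality cannot be dropped. For $p=5$ the reduction of $S(4,1)$ is reducible by \cite{Wa}, whereas $S^{(4,1)-\rho}=S^{(2)}$ is irreducible. We do not know whether the assumption $p>2r$ can be dropped.\\
2.\ Williamson \cite{Wi} showed that Lusztig's character formula for $\GL_r$ fails for some primes which are exponentially large in $r$. In view of the corollaries, one should not expect the ordinary Kazhdan--Lusztig polynomials to suffice for the typical spin decomposition numbers.\\
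3.\ As is usual in this subject, we work with supermodules. In Theorems~\ref{thm.typical} and~\ref{thm.caps} all composition factors have the same type as the module being reduced. So if the spin character labelled by $\lambda$ is self-associate, then our numbers are its ordinary decomposition numbers for the double cover of $\Sym_n$. Otherwise they are those of its restriction to the double cover of the alternating group.
\end{rems}

\section{Decomposition numbers for partitions with small parts}\label{s.caps}
In this section there is no restriction on the number of parts. Let $\Lambda$ be the set of strict partitions $\lambda$ with $\lambda_1<p$. Such a partition is determined by its arrow diagram, and each vertex carries at most one arrow of each kind. We write $\times$ for a vertex with two arrows; at vertex $j$ it represents the parts $j$ and $p-j$. The other arrows are called \emph{single}. Two members of $\Lambda$ of the same size lie in the same block if and only if they have the same single arrows, and the weight of the block is then the number of $\times$'s. Moving a $\times$ to an empty vertex further left raises a partition in the dominance order.

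Each $\mu\in\Lambda$ is restricted $p$-strict, so it labels an irreducible module $D(\mu)$ in the classification of Brundan and Kleshchev. Their regularisation theorem \cite[Thm.~1.2]{BK2} says in this case that $\la D(\mu)\ra$ has coefficient $1$ in $\sigma_\mu$, and that the other composition factors are of the form $D(\nu)$ with $\nu$ $p$-strict and $\nu\lhd\mu$. Such a $\nu$ lies in $\Lambda$. This has two consequences for the intersection $C$ of $\Lambda$ with a block. The $\sigma_\lambda$, $\lambda\in C$, and the $\la D(\mu)\ra$, $\mu\in C$, are bases of the same space. Furthermore, $\mu$ is the least dominant $\lambda\in C$ for which $D(\mu)$ occurs in $\sigma_\lambda$.

We define the \emph{cap diagram} $c_\mu$ of $\mu\in\Lambda$ recursively. Find a vertex $\oo$ and a vertex $\times$ to the right of it, neither of them already used, such that every vertex in between carries a single arrow or is already used. Join them by a cap, and repeat for as long as possible. For $\lambda\in\Lambda$ we say that $c_{\mu\lambda}$ is \emph{oriented} if the arrow diagram of $\lambda$ is obtained from that of $\mu$ by exchanging the two end vertices of some of the caps of $c_\mu$.

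For example, let $p=11$ and $\mu=(7,6,5,4,3)$. Its diagram is $\oo\,\oo\land\times\times$, and the caps join the vertices $2,4$ and the vertices $1,5$. The $\lambda$ for which $c_{\mu\lambda}$ is oriented are $\mu$, $(9,6,5,3,2)$, $(10,7,4,3,1)$ and $(10,9,3,2,1)$.

\begin{thm}\label{thm.caps}
Let $\lambda\in\Lambda$. All composition factors of a reduction of $S(\lambda)$ are of the form $D(\mu)$ with $\mu\in\Lambda$, and
$$[S(\lambda):D(\mu)]=\begin{cases}1&\text{if $c_{\mu\lambda}$ is oriented,}\\0&\text{otherwise.}\end{cases}$$
\end{thm}
\begin{proof}
The first assertion was noted above. It is enough to prove the formula for the coefficient of $\la D(\mu)\ra$ in $\sigma_\lambda$, with $\lambda$ in the intersection $C$ of $\Lambda$ and the block of $\mu$. We follow the plan of the proof of \cite[Thm.~6.1]{LiT}. We use induction on the number of caps in $c_\mu$ and, for a fixed number, on the smallest width of a cap.

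If there are no caps, then all $\times$'s of $\mu$ are to the left of all $\oo$'s. So $\mu$ dominates every member of $C$, and $D(\mu)$ occurs only in $\sigma_\mu$.

Otherwise choose a cap of smallest width, and let $j$ be its left end. All vertices strictly inside this cap carry single arrows. We will find an irreducible module $D$ whose coefficient in $\sigma_\lambda$, for $\lambda\in C$, is $1$ if $c_{\mu\lambda}$ is oriented and $0$ otherwise. The least dominant $\lambda$ with nonzero coefficient is then $\mu$, so $D=D(\mu)$. Below we display only the vertices $j$ and $j+1$. By \eqref{eq.branch}, $E_j^{(1)}$ moves a $\land$ from $j+1$ to $j$ or a $\vee$ from $j$ to $j+1$, provided that the target vertex has no arrow of the same kind.

First assume that vertex $j+1$ carries a single arrow. Let $\lambda\mapsto\lambda'$ be the bijection $C\to C'$ which exchanges the vertices $j$ and $j+1$. If the arrow is $\land$, then $E_j^{(1)}\sigma_\lambda=\sigma_{\lambda'}$, by the rule
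$$\oo\,\land\ \mapsto\ \land\,\oo\,,\qquad\times\land\ \mapsto\ \land\times\,.$$
If the arrow is $\vee$, then $E_j^{(1)}\sigma_{\lambda'}=\sigma_\lambda$, by the rule
$$\vee\,\oo\ \mapsto\ \oo\,\vee\,,\qquad\vee\times\ \mapsto\ \times\vee\,.$$
In both cases a second application of $E_j$ gives $0$. So by Lemma~\ref{lem.top}(ii), $E_j^{(1)}$ induces a bijection between the irreducible modules labelled by $C$ and by $C'$, and this bijection preserves the coefficients. The diagram $c_{\mu'}$ has as many caps as $c_\mu$, and one of them is shorter than all caps of $c_\mu$. Furthermore, $c_{\mu'\lambda'}$ is oriented if and only if $c_{\mu\lambda}$ is. By induction we can take for $D$ the module which corresponds to $D(\mu')$.

Now assume that the cap joins $j$ and $j+1$. For $\lambda\in C$ with $\oo\times$ or $\times\oo$ at these vertices, let $\lambda'$ be obtained by replacing this pair by $\land\vee$. Then $E_j^{(1)}\sigma_\lambda=\sigma_{\lambda'}$ and $E_j\sigma_{\lambda'}=0$. For the other $\lambda\in C$, which have $\oo\,\oo$ or $\times\times$ at these vertices, $E_j\sigma_\lambda=0$. By Lemma~\ref{lem.top}(ii) there is a unique irreducible module $D$ labelled by $C$ with $E_j^{(1)}\la D\ra=\la D(\mu')\ra$. Its coefficient in $\sigma_\lambda$ is the coefficient of $\la D(\mu')\ra$ in $E_j^{(1)}\sigma_\lambda$. The diagram $c_{\mu'}$ is $c_\mu$ with the chosen cap removed, and $c_{\mu\lambda}$ is oriented if and only if $\lambda'$ is defined and $c_{\mu'\lambda'}$ is oriented. So by induction $D$ has the required coefficients.
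\end{proof}

\begin{rem}
Cap diagrams of the same kind govern the finite dimensional modules of half-integer weight for the queer Lie superalgebra in characteristic $0$, see \cite{CK}. The analogy is given by subtracting $p/2$ from each part.
\end{rem}

\begin{thebibliography}{FKM}
\bibitem[BK1]{BK1} J.~Brundan and A.~Kleshchev, \emph{Projective representations of symmetric groups via Sergeev duality}, Math. Z. \textbf{239} (2002), 27--68.
\bibitem[BK2]{BK2} J.~Brundan and A.~Kleshchev, \emph{James' regularization theorem for double covers of symmetric groups}, J. Algebra \textbf{306} (2006), 128--137.
\bibitem[BS]{BS} J.~Brundan and C.~Stroppel, \emph{Highest weight categories arising from Khovanov's diagram algebra I: cellularity}, Mosc. Math. J. \textbf{11} (2011), 685--722.
\bibitem[CK]{CK} S.-J.~Cheng and J.-H.~Kwon, \emph{Finite-dimensional half-integer weight modules over queer Lie superalgebras}, Comm. Math. Phys. \textbf{346} (2016), 945--965.
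\bibitem[CdV]{CdV} A.~Cox and M.~De~Visscher, \emph{Diagrammatic Kazhdan--Lusztig theory for the (walled) Brauer algebra}, J. Algebra \textbf{340} (2011), 151--181.
\bibitem[Do]{Do} S.~Donkin, \emph{On tilting modules for algebraic groups}, Math. Z. \textbf{212} (1993), 39--60.
\bibitem[Er]{Er} K.~Erdmann, \emph{Symmetric groups and quasi-hereditary algebras}, in: Finite-dimensional algebras and related topics, Kluwer, 1994, 123--161.
\bibitem[F1]{F1} M.~Fayers, \emph{Defect 2 spin blocks of symmetric groups and canonical basis coefficients}, Represent. Theory \textbf{26} (2022).
\bibitem[F2]{F2} M.~Fayers, \emph{Comparing Fock spaces in types $A^{(1)}$ and $A^{(2)}$}, Algebr. Comb. \textbf{6} (2023).
\bibitem[FKM]{FKM} M.~Fayers, A.~Kleshchev and L.~Morotti, \emph{Decomposition numbers for abelian defect RoCK blocks of double covers of symmetric groups}, J. London Math. Soc. \textbf{109} (2024).
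\bibitem[FM]{FM} A.~Frisk and V.~Mazorchuk, \emph{Regular strongly typical blocks of $\mc O^{\mf q}$}, Comm. Math. Phys. \textbf{291} (2009), 533--542.
\bibitem[J]{J} G.~D.~James, \emph{The representation theory of the symmetric groups}, Lecture Notes in Math. 682, Springer, 1978.
\bibitem[JM]{JM} G.~D.~James and G.~E.~Murphy, \emph{The determinant of the Gram matrix for a Specht module}, J. Algebra \textbf{59} (1979), 222--235.
\bibitem[Kl]{Kl} A.~Kleshchev, \emph{Linear and projective representations of symmetric groups}, Cambridge Tracts in Math. 163, Cambridge University Press, 2005.
\bibitem[LT]{LT} B.~Leclerc and J.-Y.~Thibon, \emph{$q$-deformed Fock spaces and modular representations of spin symmetric groups}, J. Phys. A \textbf{30} (1997), 6163--6176.
\bibitem[LiT]{LiT} H.~Li and R.~Tange, \emph{A combinatorial translation principle and diagram combinatorics for the symplectic group}, arXiv preprint, November 2020.
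\bibitem[Mac]{Mac} I.~G.~Macdonald, \emph{Symmetric functions and Hall polynomials}, second edition, Oxford University Press, 1995.
\bibitem[Mo]{Mo} L.~Morotti, \emph{Composition factors of 2-parts spin representations of symmetric groups}, Algebr. Comb. \textbf{3} (2020), 1283--1291.
\bibitem[Mu]{Mu} J.~M\"uller, \emph{Brauer trees for the Schur cover of the symmetric group}, J. Algebra \textbf{266} (2003), 427--445.
\bibitem[Pe]{Pe} I.~Penkov, \emph{Characters of typical irreducible finite-dimensional $\mf q(n)$-modules}, Funct. Anal. Appl. \textbf{20} (1986), 30--37.
\bibitem[RW]{RW} S.~Riche and G.~Williamson, \emph{Smith--Treumann theory and the linkage principle}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{136} (2022), 225--292.
\bibitem[St]{St} J.~R.~Stembridge, \emph{Shifted tableaux and the projective representations of symmetric groups}, Adv. Math. \textbf{74} (1989), 87--134.
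\bibitem[Wa]{Wa} D.~B.~Wales, \emph{Some projective representations of $S_n$}, J. Algebra \textbf{61} (1979), 37--57.
\bibitem[Wi]{Wi} G.~Williamson, \emph{Schubert calculus and torsion explosion}, J. Amer. Math. Soc. \textbf{30} (2017), 1023--1046.
\end{thebibliography}

\end{document}
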